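\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm}
\usepackage[a4paper]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{E}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Ber}{Ber}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title[Topological expansion for polynomials in GUE matrices]{Topological expansion of the Stieltjes transform of selfadjoint polynomials in independent GUE matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
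We compute in every genus the cumulants of traces of the resolvent of an arbitrary selfadjoint noncommutative polynomial in independent GUE matrices. They are rational functions on powers of a single algebraic curve and satisfy loop equations of all orders. The blobbed topological recursion follows at every spectral edge where an irreducibility condition holds. We also prove that the moments of any such polynomial obey a recurrence of Harer--Zagier type.
\end{abstract}

\maketitle

\section{Introduction}

The expansion of a GUE matrix in powers of its dimension $N$ is known in great detail. Harer and Zagier \cite{HZ} found a three-term recurrence for its moments. Eynard \cite{E} showed that, for one-matrix models, all coefficients of all cumulants of the trace of the resolvent live on one Riemann surface and are computed by residues at the edges of the spectrum. This procedure became the topological recursion of Eynard and Orantin \cite{EO}. Borot, Eynard and Orantin \cite{BEO} isolated the local constraints behind it, the abstract loop equations. Borot and Shadrin \cite{BS} described all their solutions by a blobbed topological recursion, which governs multi-trace models in particular \cite{B}.

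For several matrices, such results have been tied to special forms of the model, such as the two-matrix model \cite{CEO} and the chain of matrices \cite{EP}. Even for the chain, the computation of general observables involving several matrices is listed as an open problem in \cite{O}. Sums of independent unitarily invariant matrices are accessible in all genera through higher order free cumulants \cite{BCGLS}.

Free probability, in contrast, handles any polynomial $P$ in independent GUE matrices, but explicit results concern the first two orders. The limiting spectral distribution exists by Voiculescu's theorem \cite{V}, and its Stieltjes transform is algebraic \cite{SS,A2}. Diaz, Mingo and Belinschi \cite{DMB} computed the limiting covariance for block Gaussian matrices. Belinschi, Capitaine, Dallaporta and F\'evrier \cite{BCDF} expressed it, for polynomials in a Wigner matrix and a diagonal matrix, through the logarithm of an operator, which they proved to be well defined by a spectral radius estimate. Parraud \cite{P} and Collins and Nagatsu \cite{CN} proved that expansions to all orders exist for smooth test functions. On the microscopic scale, Guionnet, Huang and Wang \cite{GHW} derived approximate loop equations in the bulk, and universality from them. To our knowledge, it has remained open whether the algebraic structure of the one-matrix expansion persists for a general $P$.

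In this paper we show that it does. For every $P$, we obtain a finite formula for every coefficient of every cumulant (Theorem \ref{formula}), exact loop equations of all orders (Theorem \ref{loop}), and a recurrence for the moments whose length does not depend on $N$ (Theorem \ref{harer}). At an edge $E\neq P(0)$ such that $P-E$ is irreducible, we prove the blobbed topological recursion (Theorem \ref{edge}). The leading singularities are then the intersection numbers of Witten and Kontsevich \cite{K}. An example shows that irreducibility cannot be dropped, and that the ordinary recursion on the spectral curve fails in general.

The main obstacle is that the Schwinger--Dyson equations of $P$ do not close on traces of its resolvent. After linearizing $P$, we use instead a duality with a Gaussian supermatrix whose size does not depend on $N$, of the kind known for one matrix \cite{BH,DE}. Resumming the vertices of degree one and two of the dual model, as in the reduction of maps to schemes \cite{CMS}, gives the finite formula. For a ratio of two characteristic polynomials, the dual model turns out to be a multidimensional residue at a solution of the matrix Dyson equation. The loop equations then say that a sum of such residues depends holomorphically on parameters. The same mechanism underlies Saito's higher residue pairings \cite{Sa}.

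Section \ref{model} describes the model and Section \ref{results} states the results. Section \ref{background} recalls what we need about linearizations and supermatrices. Section \ref{limiting} shows that the objects in our formulas are well defined, and Section \ref{prelim} establishes the duality and its first consequences. Sections \ref{secformula} to \ref{secedge} prove the four theorems. An appendix lists the classical tools.

\section{Presentation of the model}\label{model}

Let $X=(X_1,\dots,X_d)$ be independent $N\times N$ GUE matrices, with
$$\E[(X_i)_{pq}(X_j)_{rs}]=\hbar\,\delta_{ij}\delta_{ps}\delta_{qr},\qquad \hbar=N^{-1}.$$
Let $P\in\C\langle x\rangle=\C\langle x_1,\dots,x_d\rangle$ be selfadjoint and nonconstant. Let $s=(s_1,\dots,s_d)$ be free standard semicircular elements, with faithful trace $\tau$. We write $\mu_P$ for the distribution of $P(s)$ and $S_P$ for its support, which is the spectrum of $P(s)$.

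By Wick's formula \cite{MS}, the joint cumulants of traces of polynomials are finite sums
$$\kappa_n\big(\Tr f_1(X),\dots,\Tr f_n(X)\big)=\sum_{g\ge0}N^{2-2g-n}\,\tau_{g,n}(f_1,\dots,f_n).$$
The forms $\tau_{g,n}$ are multilinear. Except for $\tau_{0,1}$, they vanish when one argument is constant. We study the series
$$W_{g,n}(z_1,\dots,z_n)=\sum_{k_1,\dots,k_n\ge0}\frac{\tau_{g,n}(P^{k_1},\dots,P^{k_n})}{z_1^{k_1+1}\cdots z_n^{k_n+1}},$$
which are the genus $g$ parts of the cumulants of $\Tr(z-P(X))^{-1}$. The pair $(g,n)$ is \emph{stable} if $2g-2+n>0$.

\section{Main results}\label{results}

\subsection{Definitions}

\subsubsection{Linearization}
A \emph{linearization} of $P$ is a pencil
$$\Lambda(z;x)=b(z)-\sum_{i=1}^da_ix_i,\qquad b(z)=ze-a_0,$$
with $a_0,\dots,a_d\in M_m(\C)$ Hermitian and $e=e_{11}$, such that the lower right $(m-1)\times(m-1)$ corner $\Lambda_{22}$ is invertible over $\C\langle x\rangle$ and its Schur complement is $z-P$. Linearizations always exist \cite{HT,A}. For $z\notin S_P$, set
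$$M(z)=(\id\otimes\tau)\big[\Lambda(z;s)^{-1}\big],\qquad A(z)=M(z)a=(M(z)a_1,\dots,M(z)a_d).$$
Put $\eta(J)=\sum_{i=1}^da_iJa_i$, and define the \emph{Dyson map} on $GL_m(\C)$ by
$$\J(M)=M^{-1}+\eta(M).$$

\subsubsection{Ribbon graphs}
A \emph{tuple} is a $d$-tuple $A$ of square matrices of one size. For a word $w=i_1\cdots i_k$, we write $A_w=A_{i_1}\cdots A_{i_k}$, and $\bar w$ for the reversed word. Two tuples $A,B$, possibly of different sizes, define operators on rectangular matrices and a determinant:
$$T_{A,B}(J)=\sum_iA_iJB_i,\qquad K_{A,B}=T_{A,B}(\id-T_{A,B})^{-1},\qquad \Delta(A,B)=\det(\id-T_{A,B}).$$
The operator $T_{Ma,M'a}$ is conjugate to $J\mapsto M\eta(J)M'$. Thus $M$ is a critical point of $\J$ exactly when $\Delta(Ma,Ma)=0$.

A ribbon graph is a set of half-edges with a permutation $\sigma$ and a fixed-point-free involution $\alpha$. Its vertices, edges and faces are the cycles of $\sigma$, $\alpha$ and $\sigma\alpha$. For stable $(g,n)$, let $\mathcal G_{g,n}$ be the finite set of isomorphism classes of connected ribbon graphs of genus $g$, with $n$ labelled faces and all degrees at least $3$. Set
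\begin{equation}\label{defF}
F_{g,n}(A^1,\dots,A^n)=\sum_{\Gamma\in\mathcal G_{g,n}}\frac1{|\Aut\Gamma|}\sum_w\prod_{j=1}^n\tr\big(A^j_{w(h_1)}\cdots A^j_{w(h_k)}\big).
\end{equation}
Here $(h_1\cdots h_k)$ is the $j$-th face, and $w$ gives each half-edge a nonempty word, subject to $w(\alpha h)=\overline{w(h)}$. The sum converges for small tuples. Since $K_{A,B}(J)=\sum_{w\neq\emptyset}A_wJB_{\bar w}$, it is a polynomial in the entries of the $K_{A^j,A^l}$. Hence $F_{g,n}$ is a rational function, with poles only where some $\Delta(A^j,A^l)$, $j\le l$, vanishes. We also set
$$F_{0,1}(A)=-\tfrac12\sum_i\tr A_i^2,\qquad F_{0,2}(A,B)=-\log\Delta(A,B).$$

\subsection{Statement of results}

The first statement ensures that these functions may be evaluated at $A(z)$.

\begin{prop}\label{radius}
For $z,z'\notin S_P$, one has $\J(M(z))=b(z)$, and the spectral radius of $T_{A(z),A(z')}$ is less than $1$.
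\end{prop}

In particular $M(z)$ is not a critical point of $\J$. So the graph of $z\mapsto M(z)$ lies in one irreducible curve contained in $\{(z,M):\J(M)=b(z)\}$. The \emph{spectral curve} $\Sigma$ is the compact Riemann surface of this curve.

\begin{thm}\label{formula}
One has $W_{0,1}(z)=\tr(eM(z))$ and, for $(g,n)\ne(0,1)$,
$$W_{g,n}(z_1,\dots,z_n)=(-1)^n\frac{\partial^n}{\partial z_1\cdots\partial z_n}F_{g,n}\big(A(z_1),\dots,A(z_n)\big).$$
Thus every $W_{g,n}$ is holomorphic on $(\C\setminus S_P)^n$ and continues to a rational function on $\Sigma^n$.
\end{thm}

The loop equations hold for arbitrary matrices $a_1,\dots,a_d,e\in M_m(\C)$ and a matrix spectral parameter $b$. Let $D(b)=\det(b\otimes I_N-\sum_ia_i\otimes X_i)$, and let $\partial_e$ be the derivative in $b$ in the direction $e$. For $j\ge1$ and $f_1,\dots,f_r\in\C\langle x\rangle$, write
\begin{equation}\label{defU}
\E\Big[\frac{\partial_e^jD(b)}{D(b)}\prod_{l=1}^r\Tr f_l(X)\Big]=\sum_kN^{-k}U_k .
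\end{equation}
This means that one expands in powers of the $a_i$, takes expectations termwise, and collects the powers of $N$.

\begin{thm}\label{loop}
\begin{enumerate}
\item For small $\|b^{-1}\|$, the series $U_k$ converges. Its sum is a rational function $U_k(M)$ of the solution $M\approx b^{-1}$ of $\J(M)=b$, regular at the noncritical points of $\J$.
\item Let $M_*$ be an isolated point of a fibre $\J^{-1}(b_*)$. There is a neighbourhood $\mathcal U$ of $M_*$ such that
$$b\longmapsto\sum_{M\in\mathcal U,\ \J(M)=b}U_k(M),$$
defined at the noncritical values of $\J|_{\mathcal U}$, extends holomorphically to a neighbourhood of $b_*$.
\end{enumerate}
\end{thm}

For a linearization of $P$, the function $D(b(z))$ is proportional to the characteristic polynomial of $P(X)$. The cases $j=1$ and $j=2$ then yield the linear and quadratic loop equations. The cases $j\ge3$ are higher loop equations, in the spirit of \cite{BE,ABDKS}. Nothing is assumed on the type of the ramification at $M_*$.

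\begin{thm}\label{harer}
There are polynomials $p_0,\dots,p_L\in\C[k,N]$, not all zero, such that
$$\sum_{l=0}^Lp_l(k,N)\,\E\Tr P(X)^{k+l}=0\qquad\text{for all }k\ge0,\ N\ge1.$$
\end{thm}

We turn to the upper edge $E=\max S_P$. The lower edge is treated by changing $P$ into $-P$. Write $z=E+\zeta^2$ and
$$\omega_{g,n}=W_{g,n}\,\dd z_1\cdots\dd z_n+\delta_{g,0}\delta_{n,2}\frac{\dd z_1\dd z_2}{(z_1-z_2)^2}.$$

\begin{thm}\label{edge}
Assume that $E\ne P(0)$ and that $P-E$ is not a product of two nonconstant polynomials. Then the $\omega_{g,n}$ continue from $\zeta_j>0$ to meromorphic forms near the origin, with the following properties.
\begin{enumerate}
\item $W_{0,1}=W_{0,1}(E)-c\zeta+O(\zeta^2)$ with $c>0$, and $\omega_{0,2}-\dd\zeta_1\dd\zeta_2/(\zeta_1-\zeta_2)^2$ is holomorphic.
\item For stable $(g,n)$, the form $\omega_{g,n}$ has poles only on the hyperplanes $\zeta_j=0$.
\item For all $g,n\ge0$ and generic $I=(\zeta_1,\dots,\zeta_n)$, the form $\omega_{g,n+1}(\zeta,I)+\omega_{g,n+1}(-\zeta,I)$ is holomorphic at $\zeta=0$, and
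$$\mathcal Q_{g,n}(\zeta,I):=\omega_{g-1,n+2}(\zeta,-\zeta,I)+\sum_{\substack{h+h'=g\\ I_1\sqcup I_2=I}}\omega_{h,1+|I_1|}(\zeta,I_1)\,\omega_{h',1+|I_2|}(-\zeta,I_2)=O(\zeta^2)\,\dd\zeta^2 .$$
\end{enumerate}
\end{thm}

These are the abstract loop equations of \cite{BEO,BS}. By \cite[Section 2]{BS}, they imply the blobbed topological recursion. In particular, for stable $(g,n+1)$,
\begin{equation}\label{TR}
\omega_{g,n+1}(\zeta_0,I)-\Res_{\zeta=0}\frac{\frac12\int_{-\zeta}^{\zeta}\omega_{0,2}(\zeta_0,\cdot)}{\omega_{0,1}(\zeta)-\omega_{0,1}(-\zeta)}\,\mathcal Q'_{g,n}(\zeta,I)\quad\text{is holomorphic at }\zeta_0=0,
\end{equation}
where $\mathcal Q'_{g,n}$ is $\mathcal Q_{g,n}$ without the terms containing $\omega_{0,1}$. The purely holomorphic parts of the $\omega_{g,n}$, called blobs, are not determined by the recursion. Here they are supplied by Theorem \ref{formula}.

The irreducibility assumption holds whenever the homogeneous part of $P$ of highest degree does not factor. Examples are $x_1x_2+x_2x_1$, $\mathrm i(x_1x_2-x_2x_1)$, and $x_1^k+\dots+x_d^k$ with $d\ge2$.

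\begin{cor}\label{universal}
Under the assumptions of Theorem \ref{edge}, for stable $(g,n)$ and up to Laurent monomials of larger total degree,
$$\omega_{g,n}=(2c)^{2-2g-n}\sum_{k_1+\dots+k_n=3g-3+n}\Big(\int_{\overline{\mathcal M}_{g,n}}\psi_1^{k_1}\cdots\psi_n^{k_n}\Big)\prod_{j=1}^n\frac{(2k_j+1)!!\,\dd\zeta_j}{\zeta_j^{2k_j+2}}.$$
If moreover $E>|\min S_P|$, then for each $g\ge0$, as $k\to\infty$,
$$\tau_{g,1}(P^k)\sim\frac{c\,E^{k+3/2}}{2\sqrt\pi\,k^{3/2}}\cdot\frac1{g!}\Big(\frac{k^3}{12c^2E^3}\Big)^g.$$
\end{cor}

\begin{rmk}\rm
Let $P=x_1^2+\dots+x_d^2$. Index $\C^{d+1}$ by $0,\dots,d$ and take $b(z)=\mathrm{diag}(z,1,\dots,1)$, $a_i=e_{0i}+e_{i0}$. Then $M=\frac v{1+v}\oplus(1+v)I_d$ with $z=d+1+v^{-1}+d\,v$, so $\Sigma$ is a sphere. A direct computation gives $\Delta=(1-d\,v_1v_2)(1-v_1v_2)^d$, whence
$$\omega_{0,2}=\Big(\frac1{(v_1-v_2)^2}+\frac d{(1-v_1v_2)^2}\Big)\dd v_1\dd v_2 .$$
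This is not the fundamental bidifferential of the sphere, so the ordinary recursion on $\Sigma$ does not compute the $\omega_{g,n}$. For $d=1$, the polynomial $P-E=x_1^2-4$ factors, the extra pole passes through the edge $v=1$, and Theorem \ref{edge}(1) fails.
\end{rmk}

\section{Review of background}\label{background}

\subsection{Linearization}
The matrix $\Lambda_{22}(X)$ has a polynomial inverse, so its determinant is constant. Schur's formula gives
\begin{equation}\label{schur}
\det\Lambda(z;X)=(\det\Lambda_{22}(0))^N\det(z-P(X)).
\end{equation}
It also shows that $\Lambda(z;s)$ is invertible for $z\notin S_P$, and that the $(1,1)$ entry of its inverse is $(z-P(s))^{-1}$. Finally $b(z)^{-1}$ is holomorphic at infinity, with value $0\oplus\Lambda_{22}(0)^{-1}$. Put
$$C(z)=b(z)^{-1}a.$$
Since $\Lambda_{22}^{-1}$ is a polynomial, the tuple $C(\infty)$ is jointly nilpotent.

Two further results will be needed at the edge.
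\begin{itemize}
\item[(L1)] $P$ has a linearization with $\bigcap_{i=1}^d\ker a_i=\{0\}$. See \cite[Lemma 2.8 and Proposition 2.9]{GHW}, which build on \cite{EKN}.
\item[(L2)] Let $f\in\C\langle x\rangle$ be nonconstant and irreducible, with $f(0)=1$. For large $N$, $\det f(X)$ is an irreducible polynomial in the entries of $N\times N$ matrices $X_1,\dots,X_d$. The same holds for $\det(1-\sum_iC_i\otimes X_i)$ if the $C_i$ are not all zero and have no nontrivial common invariant subspace. See \cite[Theorem C and Lemma 4.2]{HKV}.
\end{itemize}

\subsection{Gaussian supermatrices}
Let $H$ be a finite-dimensional super vector space. An even supermatrix on $H$ has commuting entries in the positions joining basis vectors of equal parity, and anticommuting entries elsewhere. The supertrace $\str$ is cyclic on even supermatrices, and $\Ber=\exp\str\log$.

Let $A$ be a tuple of parity preserving operators on $H$, and let $K$ be $T_{A,A}$ or $K_{A,A}$. The \emph{Gaussian functional} $\G_K$ acts on polynomials in the entries of a generic even supermatrix $Q$ by Wick's rule, with
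$$\G_K[\str(QJ)\str(QJ')]=\hbar\str(JK(J'))$$
for even supermatrices $J,J'$. No integral is involved. We use the usual rules for translations, quadratic perturbations and integration by parts, only as identities of formal series.

For a permutation $\sigma$ of $\{1,\dots,k\}$, Wick's rule gives
\begin{equation}\label{wick}
\G_K\prod_{\gamma\text{ cycle of }\sigma}\str Q^{|\gamma|}=\hbar^{k/2}\sum_\alpha\sum_w\prod_{(h_1\cdots h_j)\text{ cycle of }\sigma\alpha}\str\big(A_{w(h_1)}\cdots A_{w(h_j)}\big).
\end{equation}
Here $\alpha$ runs over fixed-point-free involutions and $w(\alpha h)=\overline{w(h)}$. The $w(h)$ are letters if $K=T_{A,A}$, and nonempty words if $K=K_{A,A}$. For ordinary matrices, \eqref{wick} follows by tracking indices in $\G_K[Q_{pq}Q_{rs}]=\hbar\sum_w(A_w)_{ps}(A_{\bar w})_{rq}$. For supermatrices, a contraction merges or splits supertraces by the same rules as for traces \cite{DE}, so the formula is unchanged.

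\section{Definition of the limiting objects: proof of Proposition \ref{radius}}\label{limiting}

For one semicircular element and one further free variable, the estimate is proved in \cite{BCDF} by contraction in a hyperbolic metric. Here it is quicker to use commutators on the Fock space, as in \cite{Mi}.

Realize $s_i=l_i+l_i^*$ on the full Fock space, with vacuum $\Omega$ and orthonormal basis indexed by words. The right annihilation operators $r_i^*$ satisfy $[r_i^*,s_j]=\delta_{ij}\Pi_\Omega$, where $\Pi_\Omega$ projects on $\Omega$. Let $R=\Lambda(z;s)^{-1}$, and let $R_w\in M_m(\C)$ be the coefficients of $R\Omega$. Thus $R_\emptyset=M:=M(z)$.

Applying $[r_i^*,R]=R(a_i\otimes\Pi_\Omega)R$ to $\Omega$ gives $R_{wi}=R_wa_iM$. Hence $R_w=A(z)_wM$. The vacuum component of $\Lambda R\Omega=\Omega$ reads $(b(z)-\eta(M))M=1$. So $M$ is invertible and $\J(M)=b(z)$.

Since $R$ is bounded, $\sum_w\|A(z)_w\|_{HS}^2<\infty$. For any tuples $A,B$, the Cauchy--Schwarz inequality gives
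\begin{equation}\label{CS}
\|T_{A,B}^k\|^2\le\sum_{|w|=k}\|A_w\|_{HS}^2\sum_{|w|=k}\|B_w\|_{HS}^2 .
\end{equation}
Therefore the powers of $T_{A(z),A(z')}$ tend to $0$. \qed

\section{Preliminary results}\label{prelim}

\subsection{Duality}

\begin{lem}\label{duality}
Let $b,a_1,\dots,a_d$ be parity preserving operators on $H$, with $b$ invertible. As power series in the entries of the $a_i$,
$$\E\,\Ber\Big(b\otimes I_N-\sum_ia_i\otimes X_i\Big)^{-1}=\G_{T_{a,a}}\Ber(b-Q)^{-N}.$$
\end{lem}

\begin{proof}
The supermatrix $b^{-1}Q$ is Gaussian with operator $T_{b^{-1}a,b^{-1}a}$, so we may assume $b=1$. For a permutation $\phi$ of $\{1,\dots,k\}$ and $i:\{1,\dots,k\}\to\{1,\dots,d\}$, let $\chi_\phi(i)$ be the product of $\str(a_{i(h_1)}\cdots a_{i(h_j)})$ over the cycles of $\phi$. Write $\#$ for the number of cycles.

The left-hand side is $\E\exp\sum_{w\ne\emptyset}\str(a_w)\Tr(X_w)/|w|$. By the exponential formula and Wick's formula, it equals
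$$\sum_k\frac1{k!}\sum_{\phi,\alpha}\ \sum_{i=i\circ\alpha}\chi_\phi(i)\,N^{\#(\phi\alpha)-k/2}.$$
The right-hand side is $\G\exp(N\sum_{k\ge1}\str Q^k/k)$. By \eqref{wick}, it equals
$$\sum_k\frac1{k!}\sum_{\sigma,\alpha}\ \sum_{i=i\circ\alpha}\chi_{\sigma\alpha}(i)\,N^{\#\sigma-k/2}.$$
Put $\phi=\sigma\alpha$.
\end{proof}

\subsection{Resummation}
Suppose that $\id-T_{A,A}$ is invertible. For a formal series $\varphi$ in the entries of $Q$, define
$$\langle\varphi\rangle=\G_{K_{A,A}}\Big[\varphi\,\exp\Big(\hbar^{-1}\sum_{k\ge3}\frac{\str Q^k}k\Big)\Big].$$
This is a formal power series in $\hbar$, because all vertices have degree at least $3$.

Let $A$ be a direct sum of $|t_j|$ copies of tuples $A^j$, placed in the even part of $H$ if $t_j>0$ and in the odd part if $t_j<0$. Then $\str A_w=\sum_jt_j\tr A^j_w$. The logarithm of $\langle1\rangle$ is the sum of \eqref{wick} over connected graphs, that is,
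\begin{equation}\label{connected}
\log\langle1\rangle=\sum_{(g,n)\text{ stable}}\frac{\hbar^{2g-2+n}}{n!}\sum_{j_1,\dots,j_n}t_{j_1}\cdots t_{j_n}F_{g,n}(A^{j_1},\dots,A^{j_n}).
\end{equation}
This holds for small tuples. Each coefficient is rational, so it holds whenever no $\Delta(A^j,A^l)$ vanishes.

For an ordinary tuple $A$, let
$$\ell_A=-\tr\log\Big(1+\sum_iA_i^2-\sum_iA_ix_i\Big).$$
It is a power series in the entries of $A$ with coefficients in $\C\langle x\rangle$.

\begin{prop}\label{master}
For all $g\ge0$ and $n\ge1$, one has $\tau_{g,n}(\ell_{A^1},\dots,\ell_{A^n})=F_{g,n}(A^1,\dots,A^n)$ as power series.
\end{prop}

\begin{proof}
Let $T=T_{A,A}$, so that $T(1)=\sum_iA_i^2$. Apply Lemma \ref{duality}, translate $Q$ by $T(1)$, and absorb the term $N\tr Q^2/2$ in the covariance:
\begin{align*}
\E\,e^{\Tr\ell_A(X)}&=\G_T\det(1+T(1)-Q)^{-N}\\
&=e^{-\frac N2\tr T(1)}\,\G_T\big[e^{-N\tr Q}\det(1-Q)^{-N}\big]\\
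&=e^{NF_{0,1}(A)}\,\Delta(A,A)^{-1/2}\,\langle1\rangle .
\end{align*}
The logarithm of the left-hand side is $\sum_{g,n}N^{2-2g-n}\tau_{g,n}(\ell_A,\dots,\ell_A)/n!$. Now take for $A$ the direct sum of $t_j>0$ copies of $A^j$, $1\le j\le n$. Then $\ell_A=\sum_jt_j\ell_{A^j}$ and $\Delta(A,A)=\prod_{j,l}\Delta(A^j,A^l)^{t_jt_l}$. Use \eqref{connected} and compare the coefficients of $N^{2-2g-n}t_1\cdots t_n$.
\end{proof}

\begin{rmk}\label{insertion}\rm
The change of variables $C=(1+\sum_iA_i^2)^{-1}A$ is invertible near $0$. Up to a constant and commutators, $\ell_A=\sum_{w\neq\emptyset}\tr(C_w)x_w/|w|$.

For a word $w=i_1\cdots i_k$, take $C_i=\sum_{j:\,i_j=i}c_je_{j,j+1}$, with indices modulo $k$. Then
\begin{equation}\label{shift}
\det\Big(1-\sum_iC_i\otimes X_i\Big)=\det(1-c_1\cdots c_kX_w).
\end{equation}
So $\Tr X_w$ is the coefficient of $c_1\cdots c_k$ in $\Tr\ell_A(X)$. Replacing some arguments of $\tau_{g,n}$ in Proposition \ref{master} by words therefore amounts to taking Taylor coefficients of $F_{g,n}$ at $0$ in the corresponding tuples. These coefficients are rational in the remaining tuples, and their denominators are products of the $\Delta(A^j,A^l)$ between remaining tuples.
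\end{rmk}

\subsection{Ratios of characteristic polynomials}
Let $D_t(b)=\det(b\otimes I_N-t\sum_ia_i\otimes X_i)$. Let $\G$ be the Gaussian functional on two independent $m\times m$ matrices $Q_0,Q_1$ with commuting entries, such that
\begin{equation}\label{cov}
\G[\tr(Q_0J)\tr(Q_0J')]=-\G[\tr(Q_1J)\tr(Q_1J')]=\hbar t^2\tr(J\eta(J')).
\end{equation}

\begin{lem}\label{ratio}
Let $w_1,\dots,w_r$ be nonempty words, $r\ge0$. There is a polynomial $p$ in the entries of two $m\times m$ matrices, with coefficients in $\C[t,\hbar,\hbar^{-1}]$, such that for all invertible $b,b'$, as series in $t$,
$$\E\Big[\frac{D_t(b')}{D_t(b)}\prod_{l=1}^r\Tr X_{w_l}\Big]=\G\Big[p\big((b-Q_0)^{-1},(b'-Q_1)^{-1}\big)\Big(\frac{\det(b'-Q_1)}{\det(b-Q_0)}\Big)^N\Big].$$
\end{lem}

\begin{proof}
By \eqref{shift}, $\prod_l\Tr X_{w_l}$ is the coefficient of one monomial in $\det(1-\sum_iB_i\otimes X_i)^{-1}$, where $B$ is a direct sum of weighted cyclic shifts.

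Apply Lemma \ref{duality} on $H_0\oplus H_1\oplus H_2$, where $H_0=\C^m$ is even, $H_1=\C^m$ is odd, and $H_2$ is even and carries $B$. Use the tuple $ta\oplus ta\oplus B$ and the constant term $b\oplus b'\oplus1$. The block $Q_{\beta\gamma}$ is paired only with $Q_{\gamma\beta}$. The blocks $Q_0=Q_{00}$ and $Q_1=Q_{11}$ satisfy \eqref{cov}, since $\str=-\tr$ on $H_1$.

Put $Y=Q-(Q_0\oplus Q_1\oplus0)$ and $R=(b-Q_0)^{-1}\oplus(b'-Q_1)^{-1}\oplus1$. Then
$$\Ber\big((b\oplus b'\oplus1)-Q\big)^{-N}=\Big(\frac{\det(b'-Q_1)}{\det(b-Q_0)}\Big)^N\exp\Big(N\sum_{k\ge1}\frac{\str(RY)^k}k\Big).$$
Apply Wick's rule to $Y$ and extract the required monomial in $B$. Only finitely many terms of the exponential contribute. Indeed, every contraction involving $H_2$ has positive degree in $B$, and the other entries of $Y$ are finitely many anticommuting variables. The result is a polynomial in the entries of $R$.
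\end{proof}

\section{Proof of Theorem \ref{formula}}\label{secformula}

The formula for $W_{0,1}$ follows from Section \ref{background}. Let $(g,n)\ne(0,1)$.

The tuple $C(\infty)$ is jointly nilpotent. After one fixed conjugation, $C(z)$ is therefore as small as we wish for large $z$. So is
$$A(z)=(\id\otimes\tau)\Big[\Big(1-\sum_iC_i(z)\otimes s_i\Big)^{-1}\Big]C(z),$$
which is holomorphic at infinity. Suitable conjugates of $C(\infty)$ tend to $0$, hence so do those of $A(\infty)$, and $A(\infty)$ is jointly nilpotent.

The Dyson equation reads $M(z)b(z)=1+\sum_iA_i(z)^2$. Thus $A(z)$ and $C(z)$ are related as in Remark \ref{insertion}. For large $z_1,\dots,z_n$, Proposition \ref{master} gives
\begin{equation}\label{series}
F_{g,n}(A(z_1),\dots,A(z_n))=\sum_{w_1,\dots,w_n\neq\emptyset}\tau_{g,n}(x_{w_1},\dots,x_{w_n})\prod_{j=1}^n\frac{\tr C(z_j)_{w_j}}{|w_j|}.
\end{equation}
The series converges uniformly when its terms are grouped by total length.

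Any product of $m$ matrices $C_i(\infty)$ vanishes, so $\tr C(z)_w=O(z^{-\lfloor|w|/m\rfloor})$. Each Taylor coefficient of \eqref{series} at infinity is thus a finite sum. By \eqref{schur}, as series in $1/z$,
$$\sum_{w\ne\emptyset}\frac{\tr C(z)_w}{|w|}\Tr X_w=-\Tr\log(1-P(X)/z)+N\log(1-P(0)/z).$$
Hence \eqref{series} equals $\tau_{g,n}(-\log(1-P/z_1),\dots,-\log(1-P/z_n))$. Differentiating in each variable gives the formula. The last assertion follows from Proposition \ref{radius} and the rationality of $F_{g,n}$, or of $\Delta$ when $(g,n)=(0,2)$. \qed

The same substitution applies when some of the arguments are polynomials, as in Remark \ref{insertion}.

\section{Proof of Theorem \ref{loop}}\label{secloop}

We replace $a$ by $ta$, and let $M$ be the solution of $b=M^{-1}+t^2\eta(M)$ which equals $b^{-1}$ at $t=0$.

\subsection{Rationality}
We have $\log D_t(b)=-N\log\det M-\Tr\ell_{tMa}(X)$. The ratio $\partial_e^jD_t/D_t$ is a polynomial in the derivatives $\partial_e^i\log D_t$, $i\ge1$. Moreover $\partial_e$ acts on $M$ by the rational vector field
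$$\partial_eM=-\big(\id-t^2M\eta(\cdot)M\big)^{-1}(MeM).$$
Expand \eqref{defU} in cumulants and use Proposition \ref{master} and Remark \ref{insertion}. This shows that $U_k$ is a rational function of $(M,t)$, regular where $M$ is invertible and $\Delta(tMa,tMa)\ne0$. Assertion (1) follows.

By the end of Section \ref{secformula}, for a linearization of $P$, $U_k(M(z))$ is the coefficient of $N^{-k}$ in the expansion at $z=\infty$ of \eqref{defU} with $b=b(z)$.

\subsection{A residue formula}
By linearity we may assume that the $f_l$ are nonempty words. In Lemma \ref{ratio}, take $b'=b+\hbar ue$. The coefficient of $u^j$ on the left-hand side is $\hbar^j/j!$ times \eqref{defU}. On the right-hand side, put
$$Q_0=\lambda+\hbar\xi/2,\qquad Q_1=\lambda-\hbar\xi/2.$$
By \eqref{cov}, the covariances of $\lambda$ with itself and of $\xi$ with itself vanish, while
$$\G[\tr(\lambda J)\tr(\xi J')]=t^2\tr(J\eta(J')).$$
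In these variables $\G$ does not depend on $\hbar$. We may realize it by setting $\lambda=t^2\eta(\mu)$ and
$$\G=\exp\Big(\sum_\nu\partial_{\mu_\nu}\partial_{\xi_\nu}\Big)\Big|_{\mu=\xi=0},$$
where $\mu_\nu$ and $\xi_\nu$ are the $m^2$ entries of $\mu$ and $\xi$, indexed so that $\tr(\mu\xi)=\sum_\nu\mu_\nu\xi_\nu$.

Let $R=R(\mu)=(b-t^2\eta(\mu))^{-1}$. Then
$$\Big(\frac{\det(b'-Q_1)}{\det(b-Q_0)}\Big)^N=\Big(\frac{\det(1+\hbar R(ue+\xi/2))}{\det(1-\hbar R\xi/2)}\Big)^{1/\hbar}=e^{\tr(R\xi)}\,e^{u\tr(Re)+O(\hbar)}.$$
The coefficient of each $\hbar^ku^j$ in the last factor is a polynomial in $R$ and $\xi$. The same is true for the factor $p$. Hence $U_k$ is a finite sum of terms
$$\G\big[\varphi_\beta(R,t)\,\xi^\beta e^{\tr(R\xi)}\big],$$
with $\beta$ a multi-index and $\varphi_\beta$ a polynomial. Such a term equals
$$\sum_\gamma\frac1{\gamma!}\,\partial_\mu^{\beta+\gamma}\big[\varphi_\beta R^\gamma\big](0)=\partial_y^\beta\Big|_{y=0}\sum_\gamma\frac1{\gamma!}\,\partial_\mu^\gamma\big[\varphi_\beta\,(R+y)^\gamma\big](0).$$
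These are well-defined series in $t$, since each $\partial_\mu$ produces a factor $t^2$.

Set $\Phi_b(\mu)=\mu-R(\mu)$. We apply Good's formula (Theorem \ref{good}) in the variable $t\mu$, and obtain
\begin{equation}\label{residue}
U_k(M)=\sum_\beta\partial_y^\beta\Big|_{y=0}\ \frac{\varphi_\beta(R(\mu),t)}{\det\Phi_b'(\mu)}\Big|_{\mu=\Phi_b^{-1}(y)} .
\end{equation}
Here $\Phi_b^{-1}$ is the local inverse sending $0$ to $M$, and $b=M^{-1}+t^2\eta(M)$.

We have $R(M)=M$ and $\det\Phi_b'(M)=\Delta(tMa,tMa)$. So the right-hand side of \eqref{residue} is also rational in $(M,t)$, and regular where this determinant does not vanish. The identity, proved for small $t$, therefore holds at $t=1$ for every noncritical point $M$ of $\J$.

\subsection{Conclusion}
Let $t=1$. Near $(M_*,b_*)$, the equation $\Phi_b(\mu)=0$ is equivalent to $\J(\mu)=b$. So $M_*$ is an isolated zero of $\Phi_{b_*}$. By Theorem \ref{trace}, the sum
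$$\sum_{\mu\in\mathcal U,\ \Phi_b(\mu)=y}\frac{\varphi_\beta(R(\mu),1)}{\det\Phi_b'(\mu)}$$
extends holomorphically in $(y,b)$ near $(0,b_*)$. At a noncritical value $b$ we may differentiate it term by term in $y$ at $y=0$. In view of \eqref{residue}, this proves (2). \qed

\section{Proof of Theorem \ref{harer}}\label{secharer}

We use D-finite series over the field $\C(N)$, as Chaudhuri and Do \cite{CD} did for other one-point functions.

Choose matrices $u_\nu$ such that $\sum_\nu\tr(u_\nu J)\tr(u_\nu J')=\tr(J\eta(J'))$. Then \eqref{cov} is realized by
$$Q_0=t\sum_\nu\gamma_\nu u_\nu,\qquad Q_1=\mathrm it\sum_\nu\gamma'_\nu u_\nu,$$
with independent Gaussian variables $\gamma_\nu,\gamma'_\nu$ of variance $\hbar$. In Lemma \ref{ratio}, take $r=0$, $b=b(1/y)$ and $b'=b(1/y')$, and divide both sides by $(\det b'/\det b)^N$.

The expression under $\G$ becomes a power series in $(y,y',t,\gamma,\gamma')$. It is a rational function times the $N$-th power of a rational function, so it is D-finite. Applying $\G$ takes two steps. The first is a Hadamard product, in each Gaussian variable, with the D-finite series $\sum_k(2k-1)!!\,\hbar^k\gamma^{2k}$. The second sets these variables equal to $1$. The coefficient of $t^j$ has degree at most $j$ in $\gamma$, so setting $\gamma=1$ is the same as multiplying by $(1-\gamma)^{-1}$ and taking the diagonal in $(\gamma,t)$.

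By Theorem \ref{lipshitz} and \eqref{schur}, the series
$$\E\Big[\frac{\det(1-y'P(tX))}{\det(1-yP(tX))}\Big]\Big(\frac{1-yP(0)}{1-y'P(0)}\Big)^N$$
is thus D-finite. Apply $-y\,\partial_{y'}$ and set $y'=y$. We obtain the D-finite series
$$\sum_{k\ge1}y^k\big(\E\Tr P(tX)^k-NP(0)^k\big).$$
Its $k$-th coefficient has degree at most $k\deg P$ in $t$. So we may set $t=1$ by the same device, after substituting $y^{\deg P}$ for $y$.

It follows that $\sum_ky^k\,\E\Tr P(X)^k$ is D-finite over $\C(N)$. Its coefficients satisfy a nontrivial linear recurrence over $\C(N)[k]$, and it remains to clear denominators. \qed

\section{Proof of Theorem \ref{edge} and Corollary \ref{universal}}\label{secedge}

The $W_{g,n}$ do not depend on the linearization, so we choose one satisfying (L1). Since $E\neq P(0)$, the matrix $b(E)$ is invertible by \eqref{schur}.

\subsection{The spectral curve near the edge}
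Square root edges are known under a flatness assumption \cite{AEK} and for quadratic polynomials \cite{FKN}. We need a version in which irreducibility replaces flatness, as it does in the bulk in \cite{GHW}.

\begin{lem}\label{expand}
For every subspace $U\subset\C^m$ with $0<\dim U<m$, one has $\dim(b(E)U+\sum_ia_iU)>\dim U$.
\end{lem}

\begin{proof}
It suffices to prove that the tuple $C=C(E)$ has no nontrivial invariant subspace. By \eqref{schur} and (L2), $\det(1-\sum_iC_i\otimes X_i)$ is irreducible for large $N$. Hence exactly one composition factor of $C$ is nonzero.

If there were another factor, the first or the last factor of a composition series would be zero. The first case gives a common kernel vector of the $a_i$, against (L1). In the second case the ranges of the $a_i$ do not span $\C^m$. Since the $a_i$ are Hermitian, this also contradicts (L1).
\end{proof}

\begin{lem}\label{bounded}
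As $z\downarrow E$, $M(z)$ converges to a Hermitian matrix $M_E$ with $\J(M_E)=b(E)$.
\end{lem}

\begin{proof}
For real $z>E$, the matrix $M=M(z)$ is Hermitian, and $M'=-(\id\otimes\tau)[\Lambda^{-1}e\Lambda^{-1}]\le0$. So it is enough to bound $M$. We use a determinant inequality of the type found in operator scaling \cite{Gu}. The positive constants $c_j$ below do not depend on $z$ near $E$.

By Proposition \ref{radius}, there is $Y>0$ with $M\eta(Y)M\le Y$, namely the sum of the iterates of $J\mapsto M\eta(J)M$ on the identity. Each $Y^{-1/2}A_iY^{1/2}$ is then a contraction. Since $Mb(z)=1+\sum_iA_i^2$, we get
\begin{equation}\label{theta}
M\,\Theta(Y)\,M\le c_1Y,\qquad\text{where}\quad\Theta(Y):=b(z)Yb(z)+\eta(Y).
\end{equation}

The Dyson equation shows that the derivative of $-\log|\det M|+\frac12\sum_i\tr A_i^2$ is $\tr(eM)$. This function therefore differs from $\int\log(z-x)\,\mu_P(\dd x)$ by a constant. As $|\tr A_i^2|\le m$, we obtain $|\det M|\ge c_2$.

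Order eigenvalues decreasingly. By Lemma \ref{expand} and compactness, $\lambda_{k+1}(\Theta(\Pi))\ge c_3$ for every orthogonal projection $\Pi$ of rank $k$, $0<k<m$. Since $Y\ge\lambda_k(Y)\Pi$ for some such $\Pi$, it follows that $\lambda_{k+1}(\Theta(Y))\ge c_3\lambda_k(Y)$. Also $\lambda_1(\Theta(Y))\ge c_4\lambda_1(Y)$, because $b(E)$ is invertible. Multiplying these bounds gives
$$\det\Theta(Y)\ge c_5\,\det Y\cdot\lambda_1(Y)/\lambda_m(Y).$$
Taking determinants in \eqref{theta}, we see that $\lambda_1(Y)/\lambda_m(Y)$ is bounded. Then \eqref{theta} bounds $Mb(z)$, and hence $M$.
\end{proof}

\begin{lem}\label{fold}
Near $(E,M_E)$, the solutions of $\J(M)=b(z)$ form a smooth curve with coordinate $\zeta$, where $z=E+\zeta^2$. On this curve,
$$\tr(eM)=\tr(eM_E)-c\zeta+O(\zeta^2)\quad\text{with }c>0,$$
and $\Delta(A(\zeta_1),A(\zeta_2))$ is $\zeta_1+\zeta_2$ times a nonvanishing holomorphic function.
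\end{lem}

\begin{proof}
Let $A=M_Ea$ and $T(J)=M_E\eta(J)M_E=\sum_iA_iJA_i^*$. If $U$ is invariant under the $A_i$, it is invariant under $M_Eb(E)=1+\sum_iA_i^2$. Then $b(E)U+\sum_ia_iU\subset M_E^{-1}U$, so $U$ is trivial by Lemma \ref{expand}. Thus $T$ is irreducible.

The spectral radius of $T$ is at most $1$, by Proposition \ref{radius} and continuity. If $1$ were not an eigenvalue, the implicit function theorem would continue $M(z)$ across $E$, with Hermitian values on the real axis. Stieltjes inversion would then give $E\notin S_P$. By Theorem \ref{perron}, $1$ is therefore a simple eigenvalue of $T$, with an eigenvector $Y_0>0$.

The differential of $\J$ at $M_E$ is symmetric for the form $\tr(JJ')$, and its kernel is $\C Y_0$. Its range does not contain $e$, since $\tr(eY_0)>0$. So the solutions form a smooth curve $(z(v),M_v)$, with coordinate $v=\tr(e(M-M_E))$ and tangent $(0,Y_0)$. The curve contains the points $(z,M(z))$ for $z>E$ close to $E$, and these have $v<0$. Hence $z(v)-E$ has a zero of finite order $r\ge2$.

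Let $1-\delta(v,v')$ be the eigenvalue close to $1$ of $T_{v,v'}:J\mapsto M_v\eta(J)M_{v'}$. Then $\Delta$ is $\delta$ times a nonvanishing holomorphic function. Subtracting two Dyson equations gives
$$(\id-T_{v,v'})(M_v-M_{v'})=-(z(v)-z(v'))\,M_veM_{v'}.$$
Apply a left eigenvector of $T_{v,v'}$ depending holomorphically on $(v,v')$. At the origin it is a faithful positive functional, so it vanishes neither on $Y_0$ nor on $M_EeM_E$. We obtain
\begin{equation}\label{delta}
\delta(v,v')=u(v,v')\,\frac{z(v)-z(v')}{v-v'},\qquad u\text{ holomorphic},\quad u(0,0)\neq0.
\end{equation}

Let $v\uparrow0$. By \eqref{delta}, $\delta(v,0)\sim\beta|v|^{r-1}$ and $\delta(v,v)\sim r\beta|v|^{r-1}$ for some $\beta\ne0$. The spectral radius of the positive map $T_{v,v}$ is an eigenvalue and tends to $1$. So it equals $1-\delta(v,v)$, and $\beta>0$ by Proposition \ref{radius}. By \eqref{CS}, the squared spectral radius of $T_{v,0}$ is at most the product of those of $T_{v,v}$ and $T_{0,0}$. Thus
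$$|1-\delta(v,0)|^2\le1-\delta(v,v),$$
which forces $r\le2$. So $r=2$, and the remaining assertions follow from \eqref{delta}.
\end{proof}

Together with Theorem \ref{formula}, Lemma \ref{fold} shows that the $\omega_{g,n}$ are meromorphic near the origin. It also gives
\begin{equation}\label{w02}
W_{0,2}\,\dd z_1\dd z_2=\Big(\frac1{(\zeta_1+\zeta_2)^2}+\phi\Big)\dd\zeta_1\dd\zeta_2,\qquad\omega_{0,2}=\Big(\frac1{(\zeta_1-\zeta_2)^2}+\phi\Big)\dd\zeta_1\dd\zeta_2,
\end{equation}
with $\phi(\zeta_1,\zeta_2)$ holomorphic and symmetric. This proves assertion (1).

\subsection{Cancellation of the poles on the antidiagonals}
We now regard $F_{g,n}$ as a function of the $\zeta_j$. For stable $(g,n)$, its poles lie on the hyperplanes $\zeta_j+\zeta_l=0$, $j\le l$. We must exclude those with $j<l$. We do so by a supersymmetric Ward identity, in the manner of Parisi and Sourlas \cite{PS}.

Fix a point $(\zeta_0,\dots,\zeta_{n-1})$ near the origin at which $\zeta_0+\zeta_1=0$ and no other sum $\zeta_j+\zeta_l$, $j\le l$, vanishes. We work in a neighbourhood of this point. Consider \eqref{connected} with $A^j=A(\zeta_j)$, $t_0=1$, $t_1=-1$, and arbitrary positive integers $t_2,\dots,t_{n-1}$.

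\begin{lem}\label{ward}
Every coefficient of $\langle1\rangle$ is holomorphic at this point.
\end{lem}

\begin{proof}
The space $H$ is a direct sum of copies of $\C^m$, the first two being $H_0$, which is even, and $H_1$, which is odd. Let $\mathbf M$ and $\mathbf b$ be block diagonal, with blocks $M(\zeta_j)$ and $b(z_j)$. Let $\eta$ act blockwise. The range $V$ of $\eta$ carries the nondegenerate form $(\eta(J),\eta(J'))=\str(J\eta(J'))$.

Write $Q=\mathbf MY$ and $Z=\eta(\mathbf M)+Y$. Then $\mathbf b-Z=\mathbf M^{-1}-Y$. For $Y\in V$, up to a constant,
$$\mathcal S:=\tfrac12(Z,Z)+\str\log(\mathbf b-Z)=\tfrac12(Y,Y)-\sum_{k\ge2}\frac{\str(\mathbf MY)^k}k .$$
Inverting the quadratic part of $\mathcal S$ on $V$ gives $Q$ the covariance $K_{A,A}$. So $\langle\cdot\rangle$ is the formal Gaussian expansion of the weight $e^{-\mathcal S/\hbar}$ on $V$. In particular,
\begin{equation}\label{ibp}
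\langle\partial\varphi\rangle=\hbar^{-1}\langle\varphi\,\partial\mathcal S\rangle
\end{equation}
for every even, divergence-free, affine vector field $\partial$ on $V$.

Let $\varepsilon$ be an auxiliary anticommuting constant, and let $\theta$ be $\varepsilon$ times the identity map from $H_0$ to $H_1$. It is an even supermatrix which commutes with the $a_i$. Hence $\partial Z=[\theta,Z]$ is tangent to $V$ and preserves $(Z,Z)$. It is divergence-free, because the variation of each block of $Z$ involves only other blocks. By cyclicity,
$$\partial\mathcal S=-\str\big((\mathbf b-Z)^{-1}[\theta,\mathbf b]\big)=-(z_0-z_1)\str\big((\mathbf b-Z)^{-1}\theta e\big).$$
Moreover
$$\partial Z_{10}=\varepsilon(Z_{00}-Z_{11}),\qquad\partial Z_{00}=\partial Z_{11}=\varepsilon Z_{01}.$$

At our point $z_0=z_1$. So the value of $Z_{00}-Z_{11}$ at $Y=0$ is $M(\zeta_1)^{-1}-M(\zeta_0)^{-1}$, which has a nonzero entry $(p,q)$. The formal series $\varphi=(Z_{10})_{pq}/(Z_{00}-Z_{11})_{pq}$ satisfies $\partial\varphi=\varepsilon$. By \eqref{ibp},
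$$\langle1\rangle=(z_0-z_1)\,\hbar^{-1}\langle\psi\rangle,$$
where $\psi$ is a formal series in $Q$ whose coefficients are holomorphic near our point.

The only singular covariance is the one pairing $Q_{01}$ with $Q_{10}$. Its matrix is that of $(\id-T_{A^0,A^1})^{-1}-\id$, up to signs and ordering. The entries of these two blocks anticommute, so this matrix enters Wick's rule only through one of its minors in each term. By Jacobi's formula for the minors of an inverse, every such minor becomes holomorphic after multiplication by $\Delta(A^0,A^1)$. By Lemma \ref{fold}, each coefficient of $\langle\psi\rangle$ thus has at most a simple pole on $\zeta_0+\zeta_1=0$. The factor $z_0-z_1=(\zeta_0+\zeta_1)(\zeta_0-\zeta_1)$ cancels it.
\end{proof}

We prove by induction on $g$ that every stable $F_{g,n}$ is holomorphic where no $\zeta_j$ vanishes. This is clear for $n=1$, so let $n\ge2$. By Lemma \ref{ward}, every coefficient of \eqref{connected} is holomorphic at our point. These coefficients are polynomials in $t_2,\dots,t_{n-1}$. Extracting the coefficient of $\hbar^{2g-2+n}t_2\cdots t_{n-1}$, we find that
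$$\sum_{2h+i+j=2g+2}\frac{(-1)^j}{i!\,j!}\,F_{h,i+j+n-2}(\underbrace{\zeta_0,\dots,\zeta_0}_i,\underbrace{\zeta_1,\dots,\zeta_1}_j,\zeta_2,\dots,\zeta_{n-1})$$
is holomorphic there. Terms with $i=0$ or $j=0$ do not involve $\Delta(A^0,A^1)$. Terms with $i,j\ge1$ and $i+j>2$ have $h<g$, so the induction hypothesis applies to them.

The remaining term is $-F_{g,n}(\zeta_0,\dots,\zeta_{n-1})$. It therefore has no pole along $\zeta_0+\zeta_1=0$. By symmetry the induction is complete, and assertion (2) follows.

\subsection{The linear and quadratic equations}
For a function $f(\zeta)$, write $\mathsf Sf=f(\zeta)+f(-\zeta)$. Let $G=\Tr(z-P(X))^{-1}$. For $b=b(z)$, one has $\partial_eD/D=G$ and $\partial_e^2D/D=G^2+G'$.

By Lemma \ref{fold}, $M_E$ is isolated in its fibre, and the solutions of $\J(M)=b(z)$ near $M_E$ are $M(\pm\zeta)$. We apply Theorem \ref{loop} with $j=1,2$. It shows that $\mathsf Sf$ is holomorphic at $0$ whenever $f$ is a coefficient of the $1/N$ expansion of
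$$\E\Big[G\prod_l\Tr P(X)^{k_l}\Big]\qquad\text{or}\qquad\E\Big[G^2\prod_l\Tr P(X)^{k_l}\Big].$$
Here $G'$ can be removed, since the $z$-derivative of an even holomorphic function of $\zeta$ is holomorphic.

By linearity, the same holds for the joint cumulants of $G$, or of $G^2$, with the $\Tr P(X)^{k_l}$. The coefficients of these cumulants are the Taylor coefficients, at $z_1=\dots=z_n=\infty$, of $W_{g,n+1}(\zeta,I)$ and of
$$H_{g,n}(\zeta,I)=W_{g-1,n+2}(\zeta,\zeta,I)+\sum_{\substack{h+h'=g\\ I_1\sqcup I_2=I}}W_{h,1+|I_1|}(\zeta,I_1)\,W_{h',1+|I_2|}(\zeta,I_2).$$
Since $A(\infty)$ is jointly nilpotent, $\Delta(A(\zeta),A(\infty))=1$. So for $I$ near infinity these functions have poles only on $\zeta=0$. The coefficients of the negative powers of $\zeta$ in $\mathsf SW_{g,n+1}$ and $\mathsf SH_{g,n}$ are meromorphic functions of $I\in\Sigma^n$. They vanish near infinity, hence identically. This proves the linear equation. The extra term in $\omega_{0,2}$ is harmless, since $(z-z_1)^{-2}$ is holomorphic at $\zeta=0$.

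Let $\widehat W_{g,n}=\omega_{g,n}/\dd z_1\cdots\dd z_n$. Define $\widehat H_{g,n}$ by replacing $W$ with $\widehat W$ in the products occurring in $H_{g,n}$. By the linear equation, $\mathsf S\widehat H_{g,n}$ is still holomorphic at $0$. We have
$$\mathsf S\widehat H_{g,n}+\frac{2\mathcal Q_{g,n}}{\dd z^2}=\Xi+\sum\mathsf S\widehat W_{h,1+|I_1|}(\cdot,I_1)\ \mathsf S\widehat W_{h',1+|I_2|}(\cdot,I_2),$$
where $\Xi=0$ for $g=0$, and otherwise
$$\Xi=W_{g-1,n+2}(\zeta,\zeta,I)+W_{g-1,n+2}(-\zeta,-\zeta,I)+2\widehat W_{g-1,n+2}(\zeta,-\zeta,I).$$
The products on the right are holomorphic at $0$.

If $(g-1,n+2)$ is stable, $\Xi$ is obtained by applying $\mathsf S$ to each of the first two variables of $W_{g-1,n+2}$ and restricting to the diagonal. It is holomorphic, by assertion (2) and the linear equation in each variable. If $(g,n)=(1,0)$, then \eqref{w02} gives
$$\Xi=\frac{\phi(\zeta,\zeta)+\phi(-\zeta,-\zeta)-2\phi(\zeta,-\zeta)}{4\zeta^2},$$
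which is holomorphic because the numerator is even and vanishes at $0$.

Hence $\mathcal Q_{g,n}/\dd z^2$ is holomorphic at $0$. As $\dd z^2=4\zeta^2\dd\zeta^2$, the proof of Theorem \ref{edge} is complete. \qed

\subsection{Proof of Corollary \ref{universal}}
Give $\zeta_j^k\dd\zeta_j$ the degree $k+1$. The parts of lowest degree of $\omega_{0,1}(\zeta)-\omega_{0,1}(-\zeta)$ and of $\omega_{0,2}$ are $-4c\zeta^2\dd\zeta$ and $\dd\zeta_1\dd\zeta_2/(\zeta_1-\zeta_2)^2$. These are the initial data of the Airy curve, with $\omega_{0,1}$ multiplied by $2c$. For that curve, the topological recursion yields the displayed sum of intersection numbers, which is homogeneous of degree $-3(2g-2+n)$ \cite{K,EO}.

We argue by induction on $2g-2+n$. A monomial of negative degree has a pole in some variable. By symmetry, its coefficient in $\omega_{g,n}$ is given by the residue in \eqref{TR}. That residue preserves degrees, and its kernel has lowest degree $-3$. So no degree below $-3(2g-2+n)$ occurs, and the part of that degree obeys the Airy recursion. This proves the first assertion.

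For $n=1$ and $g\ge1$, we have $\int_{\overline{\mathcal M}_{g,1}}\psi_1^{3g-2}=1/(24^gg!)$. Hence
$$W_{g,1}(z)\sim\frac{(2c)^{1-2g}(6g-3)!!}{2\cdot24^gg!}\,(z-E)^{1/2-3g}.$$
By Theorem \ref{formula}, $E$ is the only singularity of $W_{g,1}$ in $|z|\ge E$, and there $W_{g,1}$ is meromorphic in $\sqrt{z-E}$. The transfer theorem \cite[Chapter VI]{FS} and the identity $\Gamma(3g-\frac12)=2^{1-3g}(6g-3)!!\sqrt\pi$ give the second assertion. For $g=0$ one uses the singular term $-c\sqrt{z-E}$ instead. \qed

\appendix
\section{Tools}

\begin{thm}[Good \cite{Go}]\label{good}
Let $f$ and $G=(G_1,\dots,G_p)$ be power series in $\mu_1,\dots,\mu_p$ and $t$, with $G$ divisible by $t$. Let $\mu_*$ be the formal solution of $\mu=G(\mu)$. Then
$$\sum_{\gamma}\frac1{\gamma!}\,\partial_\mu^\gamma[fG^\gamma](0)=\frac{f(\mu_*)}{\det(\id-G'(\mu_*))}.$$
\end{thm}

\begin{thm}[{\cite[Chapter 5]{GH}}]\label{trace}
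Let $\Phi_b(\mu)\in\C^p$ and $f(\mu,b)\in\C$ be holomorphic near $(\mu_*,b_*)\in\C^p\times\C^q$, and let $\mu_*$ be an isolated zero of $\Phi_{b_*}$. For a small neighbourhood $\mathcal U$ of $\mu_*$, the sum of $f(\mu,b)/\det\Phi_b'(\mu)$ over the solutions $\mu\in\mathcal U$ of $\Phi_b(\mu)=y$, defined when they are all nondegenerate, extends holomorphically to a neighbourhood of $(y,b)=(0,b_*)$.
\end{thm}

\begin{thm}[Evans and H{\o}egh-Krohn \cite{EH}]\label{perron}
The spectral radius of a map $J\mapsto\sum_iA_iJA_i^*$ on $M_m(\C)$ is an eigenvalue. If the $A_i$ are not all zero and have no nontrivial common invariant subspace, this eigenvalue is simple, and its left and right eigenvectors are positive definite.
\end{thm}

\begin{thm}[Lipshitz \cite{L1,L2}]\label{lipshitz}
Over a field of characteristic zero, call a power series in several variables D-finite if its partial derivatives span a finite-dimensional space over the rational functions. This class is stable under sums, products, derivatives, substitution of nonconstant monomials, Hadamard products, and diagonals in any two variables. A series in one variable is D-finite if and only if its coefficients satisfy a nontrivial linear recurrence with polynomial coefficients.
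\end{thm}

\end{document}
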